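\documentclass[10pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}
\newtheorem{claim}[equation]{Claim}

\newcommand{\nC}{\mathbb{C}}
\newcommand{\nP}{\mathbb{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\bT}{\mathbf{T}}

\begin{document}

\title{On linear and higher normality of singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a projective variety of fixed codimension and large dimension is $j$-normal, whatever its degree and its singularities. For rational singularities we obtain the corresponding vanishing for the higher cohomology of the ideal sheaf. We also find the sharp form of Zak's theorem on linear normality for reduced schemes, which is quadratic in the codimension, and show that Zak's original bound holds for local complete intersections.
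\end{abstract}

\maketitle

\section{Introduction}

\noindent The ground field is $\nC$. Let $X\subseteq\nP^r$ be a {\em reduced} closed subscheme of pure dimension $n$ and codimension $c\geq 1$, with ideal sheaf $I_X$. It is called {\em $j$-normal} if $H^1(I_X(j))=0$, that is, if every section of $\sO_X(j)$ comes from a form of degree $j$. It is {\em linearly normal} if this holds for $j=1$. Confirming a conjecture of Hartshorne \cite{H}, Zak \cite{Z} showed that a nonsingular $X$ with $n>2(c-1)$ is linearly normal. A question of Peskine and Van de Ven, also known as Zak's conjecture (see \cite{Br}), asks whether more generally a nonsingular $X$ satisfies
$$H^i(I_X(j))=0\quad\text{ for } i\geq1,\ j\geq 0\text{ and } n>(i+j)(c-1).$$
The case $j=0$ follows from Barth's theorem \cite{Ba}. Partial results for $j\geq 2$ were obtained by Ran \cite{R} and Alzati-Ottaviani \cite{AO} in codimension two, by Peternell-Le Potier-Schneider \cite{PLS} for $j=2$, and by Brandigi \cite{Br} when the $(j+1)$-secant lines of $X$ fill $\nP^r$.

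Zak's proof rests on the Fulton-Hansen theorem on tangent and secant varieties (see \cite{FL}). Landsberg \cite{Lan} gave another proof, in the spirit of Griffiths-Harris \cite{GH}, through the fundamental forms at a generic point. Ein-Niu \cite{EN} extended the underlying vanishing of the third fundamental form to forms of any order on singular varieties. They assume a numerical condition which for the third form says that the tangent and secant varieties agree, and they ask whether a degenerate secant variety is enough.

The purpose of this paper is to settle the corresponding global question: what remains of linear and higher normality when nothing is assumed about the singularities? The singular version of Zak's theorem in \cite{Z} involves the dimension of the singular locus. The connectedness criterion of Zak recorded in \cite[Section 5]{GP} requires multisecant lines through a generic point. Our main result needs no condition of either kind.

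\begin{theorem}\label{thm:main}
Let $X\subseteq\nP^r$ be a reduced closed subscheme of pure codimension $c$, and let $j\geq0$.
\begin{enumerate}
\item If $r\geq(2c+1)^{3\cdot j!}$, then $X$ is $j$-normal.
\item If $X$ has rational singularities, $i\geq1$ and $r\geq(2c+i)^{3\cdot j!}$, then $H^i(I_X(j))=0$.
\end{enumerate}
\end{theorem}

The bounds do not depend on the degree of $X$ or of its equations. They are much larger than the bound conjectured for nonsingular varieties, and we do not prove that conjecture. However, no linear bound is possible here: the optimal bound in (1) grows at least like $c^{j+1}$ (Example \ref{ex:union}). Moreover (2) fails without a hypothesis on the singularities (Example \ref{ex:cone}).

The idea of the proof is to translate a finite subset of the affine cone over $X$ to infinity, keeping it inside the cone. Each point imposes at most $c$ conditions on the translation. At infinity the points collide, and Taylor's formula shows that a cohomology class of $\sO_X(j)$ obeys the same interpolation formulas as a polynomial. This is a many-point, higher order variant of the join construction behind the Fulton-Hansen theorem. The Taylor expansion takes place in the ambient space, so the singularities of $X$ play no role in it.

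The theorem gives a uniform answer to the lifting problem for equations of low degree.

\begin{corollary}\label{cor:lift}
Let $X\subseteq\nP^r$ be reduced of pure codimension $c$ with $r\geq(2c+1)^{3\cdot j!}$, and let $H$ be a hyperplane containing no component of $X$. Then every form of degree $j+1$ on $H$ vanishing on the scheme $X\cap H$ lifts to a form vanishing on $X$.
\end{corollary}

The closest uniform statement that we know is the theorem of Caviglia-De Stefani \cite{CD} that a homogeneous prime ideal of height $c$ has at most $c^{2^{j+1}-3}$ minimal generators of degree $j$. Extension theorems of a similar flavor, for complete intersections of bounded degree and high rank, are due to Kazhdan-Ziegler \cite{KZ}.

For linear normality we can be much more precise.

\begin{theorem}\label{thm:linear}
Let $X\subseteq\nP^r$ be a reduced closed subscheme of pure dimension $n$ and codimension $c$. Then $X$ is linearly normal in each of the following cases:
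\begin{enumerate}
\item $n>(c+1)^2/4$;
\item $X$ is irreducible and $n>(c+3)^2/8$;
\item $X$ is a local complete intersection and $n>2(c-1)$.
\end{enumerate}
\end{theorem}

The bound in (1) is sharp for every $c\geq2$ (Example \ref{ex:union}). The bound in (2) is asymptotically sharp: for every $c\geq5$ there is an irreducible variety with $n=\lfloor(c+2)^2/8\rfloor+1$ which is not linearly normal (Example \ref{ex:irreducible}). Thus Zak's theorem as stated is false for singular varieties, for instance for a $19$-fold in $\nP^{29}$. By (3) it remains true for local complete intersections, even if they are singular in codimension one.

The proof of (3) uses Ran's idea \cite{R} of interpolating along multisecant lines. It also shows that the conjectured range for $j$-normality can fail only when these lines degenerate.

\begin{theorem}\label{thm:secant}
Let $X\subseteq\nP^r$ be reduced of pure dimension $n$ and codimension $c$, and let $j\geq1$. Suppose that a generic point of $\nP^r$ lies on a line containing $j+1$ distinct points of $X$. If $n>(j+1)(c-1)$, then $X$ is $j$-normal.
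\end{theorem}

\bigskip
Section 2 develops the translation argument. Section 3 treats Zariski tangent spaces and multisecant lines. In Section 4 we construct the examples and then prove the results stated above.

\bigskip
\noindent{\bf Convention.} We write $\nP^r=\nP(V)$ for the space of lines in $V$ and $\widehat X\subseteq V$ for the affine cone over $X$. A section of $\sO_X(j)$ is regarded as a regular function on $\widehat X-\{0\}$, homogeneous of degree $j$. For $x\in X$, singular or not, $\widehat\bT_x(X)\subseteq V$ is the Zariski tangent space of $\widehat X$ at a nonzero vector over $x$, and $\bT_x(X)\subseteq \nP^r$ is its projectivization. A variety is reduced and irreducible. We use repeatedly that if $f$ is a morphism from a variety to a nonsingular variety and $Z$ is closed of pure codimension $e$ in the target, then every component of $f^{-1}(Z)$ has codimension at most $e$.

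\section{Translation of finite subsets}

\noindent The goal of this section is to show that the cohomology of $\sO_X(j)$ behaves like that of $\sO_{\nP^r}(j)$ on every small linear section. Here $X\subseteq\nP^r$ is an arbitrary reduced closed subscheme of pure codimension $c$.

\subsection{Two lemmas}$ $
\medskip

The first lemma says that a linear relation satisfied by polynomials of degree at most $j$ is also satisfied by principal parts of order $j$.

\begin{lemma}\label{lm:taylor}
Let $R$ be a $\nC$-algebra. Let $a_0,\ldots,a_k\in R$ and $v_0,\ldots,v_k\in V\otimes R$ satisfy $\sum_l a_lP(v_l)=0$ for every polynomial $P$ on $V$ of degree $\leq j$. Let $y\in V\otimes R$ and let $t\in R$ with $t^{j+1}=0$. If $\phi=G/M$ is a quotient of polynomials on $V$ and $M(y)$ is a unit, then
$$\sum_{l=0}^k a_l\,\phi(y+tv_l)=0.$$
\end{lemma}

\begin{proof}
By Taylor's formula, $\phi(y+tv_l)=\sum_{|{\bf p}|\leq j}\frac{1}{{\bf p}!}\,t^{|{\bf p}|}\,(\partial^{\bf p}\phi)(y)\,v_l^{\bf p}$. By assumption $\sum_la_lv_l^{\bf p}=0$ for every multi-index with $|{\bf p}|\leq j$.
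\end{proof}

The second lemma collects two standard facts.

\begin{lemma}\label{lm:KV}
Let $\pi:C\to B$ be a projective surjective morphism of nonsingular varieties, and let $d=\dim C-\dim B$.
\begin{enumerate}
\item If $A$ is a $\pi$-nef and $\pi$-big line bundle, then $H^q(C,A^{-1})=0$ for $q<d$.
\item If $d=0$, then $\pi^*:H^q(B,\sO_B)\to H^q(C,\sO_C)$ is injective for all $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The relative Kawamata-Viehweg theorem \cite{KMM} says that $R^p\pi_*(\omega_C\otimes A)=0$ for $p>0$. By Grothendieck duality,
$$R\pi_*A^{-1}\cong R\sH om\big(\pi_*(\omega_C\otimes A),\omega_B\big)[-d].$$
This complex has no cohomology sheaves in degrees $<d$, and hence no hypercohomology in those degrees.

(2) The composition $\sO_B\to R\pi_*\sO_C\to R\pi_*\omega_{C/B}\to\sO_B$ of the pullback, the Jacobian and the trace is multiplication by $\deg\pi$.
\end{proof}

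\subsection{Restriction to a small linear space}

\begin{proposition}\label{p:translation}
Let $j,q\geq0$ and $\kappa\in H^q(X,\sO_X(j))$. Let $\Pi\subseteq\nP^r$ be a linear space of dimension $m$ meeting $X$, and assume
$$r\geq c\left(\binom{m+1+j}{j}+1\right)+q.$$
\begin{enumerate}
\item If $q=0$, there is a form of degree $j$ which agrees with $\kappa$ at every point of $X\cap\Pi$.
\item If $q>0$, then $g^*\kappa=0$ in $H^q(T,g^*\sO_X(j))$ for every morphism $g:T\to X$ from a nonsingular projective variety with $g(T)\subseteq\Pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of nonzero vectors of $\widehat X\cap\widehat\Pi$. The polynomials of degree $\leq j$ restrict to a space of functions on $\Sigma$ of some dimension $k\leq\binom{m+1+j}{j}$. Choose $v_1,\ldots,v_k\in\Sigma$ whose evaluations form a basis of its dual, and polynomials $P_1,\ldots,P_k$ of degree $\leq j$ representing the dual basis. Then
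\begin{equation}\label{eq:interpolation}
P(v)=\sum_{l=1}^kP_l(v)P(v_l)\quad\text{for all } v\in\Sigma\text{ and all } P\text{ of degree}\leq j.
\end{equation}

We treat the two cases together. Fix $g:T\to X$ as in (2), and let $B$ be the complement of the zero section in the total space of $g^*\sO_X(-1)$. It is a nonsingular variety with a tautological morphism $v_0:B\to\Sigma$. Regard $v_1,\ldots,v_k$ as constant maps on $B$. Define regular functions on $B$ by $a_0=1$ and $a_l=-P_l(v_0)$ for $l\geq1$. Then (\ref{eq:interpolation}) gives
\begin{equation}\label{eq:relation}
\sum_{l=0}^ka_lP(v_l)=0\ \text{ on } B,\quad\text{for all } P\text{ of degree}\leq j.
\end{equation}

Consider the translations which keep all $k+1$ vectors in the cone, namely the closed set
$$\{(b,y)\in B\times V\mid y+v_l(b)\in\widehat X\text{ for } l=0,\ldots,k\}.$$
It contains $B\times\{0\}$, and its components have codimension at most $(k+1)c$. Choose a component containing $B\times\{0\}$, and let $\bar C$ be its closure in $B\times\nP(V\oplus\nC)$. We use coordinates $[y:t]$ on the second factor, so that $V$ is the chart $t=1$. By the assumption on $r$,
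\begin{equation}\label{eq:dim}
\dim\bar C-\dim B\geq r+1-(k+1)c>q.
\end{equation}

For each $l$, the formula $[y+tv_l]$ gives a rational map from $\bar C$ to $X$, which is regular along $B\times\{0\}$ and along $t=0$. Take a projective resolution $\mu:C\to\bar C$ on which all of these become morphisms $g_l:C\to X$. Let $A$ be the pullback to $C$ of $\sO_{\nP(V\oplus\nC)}(1)$. It is nef and big over $B$. The section $y+tv_l$ of $V\otimes A$ maps $A^{-1}$ into the subbundle $g_l^*\sO_X(-1)$ of $V\otimes\sO_C$. Dually we obtain a map $g_l^*\sO_X(1)\to A$, which sends a linear form $z$ to $z(y+tv_l)$. Let $\kappa_l\in H^q(C,A^j)$ be the image of $g_l^*\kappa$ under the $j$-th power of this map, and put
$$\gamma=\sum_{l=0}^ka_l\kappa_l\in H^q(C,A^j).$$

\begin{claim}\label{cl:zero}
The class $\gamma$ is zero.
\end{claim}

{\em Proof of Claim}. Let $D\subseteq C$ be the Cartier divisor defined by the section $t^{j+1}$ of $A^{j+1}$. There is an exact sequence
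$$0\longrightarrow A^{-1}\longrightarrow A^j\longrightarrow A^j|_D\longrightarrow0.$$
By (\ref{eq:dim}) and Lemma \ref{lm:KV} (1) we have $H^q(C,A^{-1})=0$. So it is enough to show that $\gamma|_D=0$.

Let $z_0,\ldots,z_r$ be coordinates on $V$. Represent $\kappa$ by a \v Cech cocycle $(\phi_I)$ on the standard affine cover of $X$. Each $\phi_I$ is the restriction of a homogeneous Laurent polynomial of degree $j$, which we also call $\phi_I$, whose denominator is a monomial in the $z_\alpha$ with $\alpha\in I$. On the underlying set of $D$ all the maps $g_l$ are equal to $[y]$. Hence they pull back the standard cover to one and the same open cover $\{z_\alpha(y)\neq0\}$ of $D$. On this cover $\kappa_l|_D$ is represented by the cocycle $(\phi_I(y+tv_l))$. Thus $\gamma|_D$ is represented by the cocycle with components
$$\sum_{l=0}^ka_l\,\phi_I(y+tv_l).$$
After trivializing $A$ locally, these components vanish by (\ref{eq:relation}) and Lemma \ref{lm:taylor}. The claim follows.

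\medskip
We now restrict to the trivial translation. The morphism $\mu^{-1}(B\times\{0\})\to B$ is projective and surjective. Take the closure of a closed point of its generic fiber and resolve it. This gives a nonsingular variety $B'$ with a morphism to $\mu^{-1}(B\times\{0\})$, such that $B'\to B$ is projective, surjective and generically finite. On $B'$ we have $y=0$, the section $t$ trivializes $A$, and $g_l=[v_l]$. The class $\kappa_0$ pulls back on $B'$ to the pullback of
$$g^*\kappa\in H^q(T,g^*\sO_X(j))\subseteq\bigoplus_{p\in\mathbb Z}H^q(T,g^*\sO_X(p))=H^q(B,\sO_B).$$
For $l\geq1$ the map $g_l$ is constant on $B'$. So $\kappa_l$ pulls back to zero if $q>0$, and to the constant $\kappa(v_l)$ if $q=0$.

If $q>0$, then Claim \ref{cl:zero} and Lemma \ref{lm:KV} (2) give $g^*\kappa=0$, which is (2). If $q=0$, let $T$ run through the points of $X\cap\Pi$. The claim gives $\kappa(v)=\sum_{l=1}^kP_l(v)\kappa(v_l)$ for all $v\in\Sigma$. The right-hand side is a polynomial in $v$. Since $\kappa$ is homogeneous, the degree $j$ part of this polynomial is the form required in (1).
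\end{proof}

\section{Zariski tangent spaces and multisecant lines}

\noindent This section contains two refinements of the method. The first translates generic points, for which the Terracini lemma gives a better count of conditions. The second moves collinear points along their line.

\subsection{Zariski tangent spaces}$ $
\medskip

We use Palatini's lemma (see \cite{Ad}) in the following form. Let $Y\subseteq\nP(V)$ be a nondegenerate variety, and let $\sigma_p(Y)$ be the closure of the union of the spans of $p$ points of $Y$. If $\sigma_{p+1}(Y)\neq\nP(V)$, then $\dim\sigma_{p+1}(Y)\geq\dim\sigma_p(Y)+2$.

\begin{theorem}\label{thm:tangent}
Let $Y\subseteq\nP(V)$ be a nondegenerate reduced closed subscheme of pure dimension $n$ and codimension $e$. Suppose that $n>e^2/4$, or that $Y$ is irreducible and $n>(e+2)^2/8$. Then
$$\bigcup_{x\in Y}\bT_x(Y)=\nP(V).$$
\end{theorem}

\begin{proof}
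We may assume $e\geq1$. Let $k$ be the least integer for which there are components $Y_0,\ldots,Y_k$ of $Y$, not necessarily distinct, such that $\widehat Y_0+\cdots+\widehat Y_k$ is dense in $V$. It exists because $\widehat Y$ contains a basis of $V$, and $k\geq1$. Take a generic point $(v_0,\ldots,v_k)$ of $\prod\widehat Y_l$. Let $T_l\subseteq V$ be the tangent space of $\widehat Y_l$ at $v_l$, and let $N_l\subseteq V^*$ be its annihilator, which has dimension $e$.

By the Terracini lemma and the minimality of $k$, the spaces $T_l$ span $V$ but no $k$ of them do. So for each $p$ there is a linear form $h_p$ which lies in $N_l$ for all $l\neq p$ and does not lie in $N_p$. These forms are linearly independent. It follows that
$$m:=\min_{l\geq1}\dim(N_0\cap N_l)\geq k-1.$$
If $Y$ is irreducible, we also have $m\geq2k-3$. This is trivial for $k=1$. For $k\geq2$ the number $m$ is the codimension of $\sigma_2(Y)$, and $\sigma_k(Y)\neq\nP(V)$, so Palatini's lemma gives $m\geq1+2(k-2)$.

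For $l\geq1$, the space $N_l$ meets $N_0\oplus\nC h_0$ in dimension at least $m+1$. Hence $\dim\sum_lN_l\leq e+1+k(e-m-1)$. Since $\dim V=n+e+1$, we get
$$\dim\bigcap_{l=0}^kT_l\geq n-k(e-m-1).$$
The right-hand side is positive. Indeed, $k(e-m-1)\leq k(e-k)\leq e^2/4$ in general, and $k(e-m-1)\leq k(e+2-2k)\leq(e+2)^2/8$ in the irreducible case.

The differential of the map $\prod\widehat Y_l\to V^k$, $(v_0,\ldots,v_k)\mapsto(v_1-v_0,\ldots,v_k-v_0)$, has kernel isomorphic to $\bigcap T_l\neq0$ at a generic point. By generic smoothness its fibers have positive dimension. Thus the set of $y\in V$ such that $y+v_l\in\widehat Y$ for all $l$ is unbounded. Choose a sequence $y_\nu$ in this set such that $t_\nu=1/|y_\nu|$ tends to $0$ and $u_\nu=t_\nu y_\nu$ tends to a vector $u\neq0$. Then $u_\nu+t_\nu v_l\in\widehat Y$, so $u\in\widehat Y$. For every form $F$ vanishing on $Y$ we have
$$dF_u(v_l-v_0)=\lim_{\nu\to\infty}\frac{F(u_\nu+t_\nu v_l)-F(u_\nu+t_\nu v_0)}{t_\nu}=0.$$
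Therefore $\widehat\bT_{[u]}(Y)$ contains $v_1+\cdots+v_k-kv_0$. Vectors of this form are dense in $V$. The union of the spaces $\bT_x(Y)$ is closed because $Y$ is projective, so it is all of $\nP(V)$.
\end{proof}

\subsection{Multisecant lines}$ $
\medskip

Let $X\subseteq\nP^r$ be reduced of pure dimension $n$ and codimension $c$. Let $\sH_m$ be the variety of pairs $(\ell,Z)$, where $\ell\subseteq\nP^r$ is a line and $Z\subseteq\ell$ is a subscheme of length $m$. It is nonsingular and projective of dimension $2r-2+m$. Let $\sH_m(X)$ be the closed subset where $Z$ is a subscheme of $X$. Its expected dimension is
$$d_m=2r-2-m(c-1).$$
Note that $d_{j+2}\geq r$ if and only if $n>(j+1)(c-1)$.

\begin{lemma}\label{lm:expected}
If $Z$ is reduced, or if $X$ is a local complete intersection, then every component of $\sH_m(X)$ through $(\ell,Z)$ has dimension at least $d_m$.
\end{lemma}

\begin{proof}
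In the first case, on the \'etale cover which orders the points of $Z$, the set $\sH_m(X)$ is the preimage of $X^m\subseteq(\nP^r)^m$. In the second case $X$ is defined by $c$ equations near $Z$, and each of them gives $m$ local equations for $\sH_m(X)$.
\end{proof}

\begin{lemma}\label{lm:line}
Let $s\in H^0(\sO_X(j))$, and let $(\ell,Z)$ be a point with $\ell\not\subseteq X$ on a component of $\sH_{j+2}(X)$ of dimension at least $r$. Then $s|_Z$ is the restriction of a form of degree $j$ on $\ell$.
\end{lemma}

\begin{proof}
Choose $z\in\ell-X$. The universal line over the given component has dimension at least $r+1$, so all components of the fibers of its map to $\nP^r$ have positive dimension. Hence there is a complete irreducible curve in $\sH_{j+2}(X)$ through $(\ell,Z)$ all of whose lines contain $z$. Let $B$ be its normalization. A line through $z$ meets $X$ in a finite scheme, so the map from $B$ to the space $\nP^{r-1}$ of lines through $z$ is nonconstant. The pullback $A$ of $\sO_{\nP^{r-1}}(1)$ to $B$ therefore has positive degree.

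Identify $\nP^r-\{z\}$ with the total space of $\sO_{\nP^{r-1}}(1)$, and let $\tau$ be the fiber coordinate. The universal subscheme over $B$ lies in the total space of $A$ and is finite and flat of degree $j+2$ over $B$. It maps to $X$ as a scheme, since its fibers do and $B$ is reduced. The pullback of $s$ to it can be written uniquely as
$$s_0+s_1\tau+\cdots+s_{j+1}\tau^{j+1},\qquad s_p\in H^0(B,A^{j-p}).$$
As $H^0(B,A^{-1})=0$, the last coefficient vanishes. At a point of $B$ over $(\ell,Z)$ this is the assertion.
\end{proof}

\begin{proposition}\label{p:trace}
Let $j\geq1$ and $n>(j+1)(c-1)$. Suppose that $\sH_{j+1}(X)$ has a component $W$ of dimension at least $d_{j+1}$ whose lines cover $\nP^r$. Then $X$ is $j$-normal.
\end{proposition}

\begin{proof}
Let $S=\{(\ell,Z,x)\mid(\ell,Z)\in W,\ x\in\ell\}$, with its surjective projection $\pi:S\to\nP^r$. Let $s\in H^0(\sO_X(j))$. The restriction maps $H^0(\sO_\ell(j))\to H^0(\sO_Z(j))$ form an isomorphism of vector bundles on $W$. So the forms which interpolate $s$ on the schemes $Z$ define a section $\tilde s\in H^0(S,\pi^*\sO_{\nP^r}(j))$.

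We check that $\tilde s(\ell,Z,x)=s(x)$ whenever $x\in X$. This is clear if $x\in Z$ or if $\ell\subseteq X$. Otherwise, let $R$ be a component of $\pi^{-1}(X)$ through $(\ell,Z,x)$. Then
$$\dim R\geq d_{j+1}+1-c=d_{j+2}\geq r.$$
Adding the point to the divisor defines a finite map $R\to\sH_{j+2}$. Its image lies in $\sH_{j+2}(X)$, because this is so on the dense open subset where the point is not in the divisor. By Lemma \ref{lm:line}, $s|_{Z+x}$ is the restriction of a form of degree $j$ on $\ell$. This form is the one interpolating $s$ on $Z$, which gives the equality.

The section $\tilde s$ maps $S$ to the total space of $\sO_{\nP^r}(j)$. The image is a complete variety which dominates $\nP^r$, so it is a hypersurface finite over $\nP^r$. In terms of the fiber coordinate $\tau$ it has an equation
$$\tau^d+G_1\tau^{d-1}+\cdots+G_d=0,\qquad G_p\in H^0(\sO_{\nP^r}(pj)).$$
By the previous paragraph, the only root over a point $x\in X$ is $s(x)$. Hence $s=-G_1/d$ on $X$.
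\end{proof}

\section{Normality and vanishing}

\noindent We first give the examples which limit what can be true, and then prove the statements of the Introduction.

\subsection{Examples}

\begin{example}\label{ex:union}
Let $a,b,j\geq1$ and $k=\binom{a+j}{j}$. Choose generic vectors $w_0,\ldots,w_k\in\nC^{a+1}$, so that a form of degree $j$ on $\nC^{a+1}$ is uniquely determined by arbitrary values at any $k$ of them. Let $V=\nC^{a+1}\oplus\Lambda_0\oplus\cdots\oplus\Lambda_k$ with $\dim\Lambda_l=b$, and put
$$X=X_0\cup\cdots\cup X_k,\qquad X_l=\nP\Big(\nC w_l\oplus\bigoplus_{p\neq l}\Lambda_p\Big).$$
Then $c=a+b$ and $n=b\binom{a+j}{j}$. For each $l$, let $F_l$ be the form of degree $j$ on $\nC^{a+1}$ with $F_l(w_p)=\delta_{0p}$ for all $p\neq l$, and pull it back to $V$. The forms $F_l$ and $F_{l'}$ agree on $X-(X_l\cup X_{l'})$. The $X_l$ have no common point, so the open sets $X-X_l$ cover $X$, and the $F_l$ glue to a section $s\in H^0(\sO_X(j))$. A form on $V$ inducing $s$ would vanish at $w_1,\ldots,w_k$ but not at $w_0$, which is impossible. So $X$ is not $j$-normal.

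For $j=1$ we have $n=b(c+1-b)$, whose maximum for a given $c\geq2$ is $\lfloor(c+1)^2/4\rfloor$. For any fixed $j$, the choice $b=\lfloor c/2\rfloor$ gives $n$ of order $c^{j+1}$.
\end{example}

\begin{example}\label{ex:irreducible}
Let $k\geq2$ and $b\geq1$, and write $S_d$ for the space of binary forms of degree $d$. For $w\in\nP^1$, let $L_w\subseteq S_{2k}^*$ be the line spanned by evaluation at $w$, and let $\Lambda_w\subseteq S_k^{\oplus b}$ be the space of tuples vanishing at $w$. Then
$$Y=\bigcup_{w\in\nP^1}\nP(L_w\oplus\Lambda_w)\subseteq\nP(S_{2k}^*\oplus S_k^{\oplus b})$$
is a nondegenerate projective variety of dimension $kb+1$. Define the rank of $u\in S_{2k}^*$ to be the rank of the bilinear form $(f,h)\mapsto u(fh)$ on $S_k$. Choose $u_0$ of rank $k+1$, for instance a sum of evaluations at $k+1$ distinct points, and let $p=[u_0:0]$.

A vector on a secant line of $Y$ has first component of rank at most $2$. The same holds for a tangent vector at a point $[u:f]\in Y$ with $u\neq0$, since its first component is tangent to the cone over the rational normal curve. Now consider a point $[0:f]\in Y$, and let $f_l$ be a nonzero entry of $f$. The quadratic equations $u(f_lh)=0$, $h\in S_k$, hold on $Y$. Differentiating them shows that the first component of a tangent vector at $[0:f]$ annihilates $f_lS_k$, and so has rank at most $k$.

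Thus $p$ lies on no secant line and in no Zariski tangent space of $Y$. Projection from $p$ maps $Y$ isomorphically onto a variety $X$ which is not linearly normal, with
$$c=2k+b-2,\qquad n=k(c+2-2k)+1.$$
For $c\geq5$, taking $k$ to be an integer nearest to $(c+2)/4$ gives $n=\lfloor(c+2)^2/8\rfloor+1$. For $k=3$ and $b=6$ we obtain a $19$-fold in $\nP^{29}$, which satisfies $n>2(c-1)$.
\end{example}

\begin{example}\label{ex:cone}
Let $m\geq1$. Example \ref{ex:union} with $a=b=1$ gives a reduced $Y\subseteq\nP^{m+3}$ of pure codimension two which is not $m$-normal. Let $X\subseteq\nP^{m+4}$ be the cone over $Y$. Its homogeneous coordinate ring is obtained from that of $Y$ by adjoining a variable, so the K\"unneth formula for local cohomology gives
$$H^2(I_X(j))\cong\bigoplus_{p>j}H^1(I_Y(p)).$$
This is nonzero for $j<m$. As $m$ is arbitrary, Theorem \ref{thm:main} (2) does not extend to all reduced schemes, with any bound on $r$.
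\end{example}

\subsection{Proofs of the main results}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
Fix $c$ and $i\geq1$. Call $X$ {\em admissible} if it is reduced of pure codimension $c$ and, in case $i\geq2$, has rational singularities. By the Bertini theorems, a generic hyperplane section of an admissible scheme of positive dimension is admissible. Define a nondecreasing sequence by
$$r_{-1}=c+i,\qquad r_j=c\left(\binom{r_{j-1}+j}{j}+1\right)+i-1\quad\text{for } j\geq0.$$
We prove by induction on $j\geq-1$ that $H^i(I_X(j))=0$ for every admissible $X\subseteq\nP^r$ with $r\geq r_j$.

For $j=-1$ we have $H^i(I_X(-1))\cong H^{i-1}(\sO_X(-1))$ and $\dim X\geq i$. If $i=1$, this group vanishes because $X$ is reduced and has no isolated points. If $i\geq2$, it can be computed on a resolution of $X$, where it vanishes by Lemma \ref{lm:KV} (1) with $B$ a point.

Now let $j\geq0$ and $r\geq r_j$. For an admissible $X'\subseteq\nP^{r'}$ and a hyperplane $H$ containing no component of $X'$, there is an exact sequence
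\begin{equation}\label{eq:restriction}
0\longrightarrow I_{X'}(j-1)\longrightarrow I_{X'}(j)\longrightarrow I_{X'\cap H/H}(j)\longrightarrow0.\tag{$*$}
\end{equation}
If $r'\geq r_{j-1}$, the induction hypothesis shows that $H^i(I_{X'}(j))\to H^i(I_{X'\cap H/H}(j))$ is injective. Apply this to successive generic hyperplane sections of $X$. We arrive at a linear space $\Pi$ of dimension $m=r_{j-1}-1$ such that $X_0=X\cap\Pi$ is nonempty and admissible, and the restriction map
$$\rho:H^i(I_X(j))\longrightarrow H^i(I_{X_0/\Pi}(j))$$
is injective. On the other hand, $r\geq r_j$ is exactly the hypothesis of Proposition \ref{p:translation} for this $m$ and $q=i-1$.

If $i=1$, the source and the target of $\rho$ are the spaces $H^0(\sO_X(j))$ and $H^0(\sO_{X_0}(j))$ modulo forms of degree $j$. Since $X_0$ is reduced, Proposition \ref{p:translation} (1) gives $\rho=0$. If $i\geq2$, then $\rho$ is the restriction map $H^{i-1}(\sO_X(j))\to H^{i-1}(\sO_{X_0}(j))$. Since $X_0$ has rational singularities, the target injects into the corresponding group on a resolution of $X_0$. So Proposition \ref{p:translation} (2) gives $\rho=0$. In both cases $H^i(I_X(j))=0$, and the induction is complete.

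It remains to estimate $r_j$. Put $u=2c+i$, so that $r_0+1=u$. For $j\geq1$, the inequality $\binom{a+j}{j}\leq(a+1)^j$ gives $r_j+1\leq u(r_{j-1}+1)^j$. Hence $r_j+1\leq u^{e_j}$, where $e_0=1$ and $e_j=je_{j-1}+1$. Finally $e_j=j!\sum_{p=0}^j1/p!<3\cdot j!$.
\end{proof}

\begin{remark}
For $j=0$ the proof gives $r_0=2c+i-1$. So if $X$ has rational singularities, then $H^q(\sO_X)=0$ for $0<q\leq n-c$, which is exactly Barth's range. For $j\geq2$ we do not know the optimal bound in Theorem \ref{thm:main}.
\end{remark}

\begin{proof}[{\bf Proof of Corollary \ref{cor:lift}}]
By the sequence \eqref{eq:restriction} in degree $j+1$, the obstruction to lifting lies in $H^1(I_X(j))$. This group vanishes by Theorem \ref{thm:main} (1).
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:linear}}]
Let $s\in H^0(\sO_X(1))$.

(1) and (2). Suppose that $s$ is not the restriction of a linear form. Let $Y$ be the image of $X$ under $[v]\mapsto[v:s(v)]$, and let $V'\subseteq V\oplus\nC$ be the span of $\widehat Y$. Then $V'$ is not the graph of a linear function, so it contains $p=(0,1)$. The subscheme $Y$ is nondegenerate in $\nP(V')$, of codimension at most $c+1$. By Theorem \ref{thm:tangent}, the vector $p$ is tangent to $\widehat Y$ at some nonzero vector $(v,s(v))$. But near $v$ the function $s$ is the restriction of a function $\phi$ which is regular on an open subset of $V$. Hence the Zariski tangent space of $\widehat Y$ at $(v,s(v))$ lies in the graph of $d\phi_v$, which does not contain $p$. This is a contradiction.

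(3). We use induction on $c$, as in \cite[Section 4]{Br}, starting from the trivial case $c=0$. If the lines of $\sH_2(X)$ cover $\nP^r$, then so do the lines of one component, and we conclude by Lemma \ref{lm:expected} and Proposition \ref{p:trace}. Otherwise projection from a generic point embeds $X$ in $\nP^{r-1}$. The image is a reduced local complete intersection of codimension $c-1$, and it is linearly normal by induction. So $s$ comes from a linear form on $\nP^{r-1}$, and hence from one on $\nP^r$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:secant}}]
By assumption, $\sH_{j+1}(X)$ has a component whose lines cover $\nP^r$ and which contains a pair $(\ell,Z)$ with $Z$ reduced. It has dimension at least $d_{j+1}$ by Lemma \ref{lm:expected}, so Proposition \ref{p:trace} applies.
\end{proof}

\end{document}
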